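# Dynamic Tree Edit Distance: A $(1+o(1))$-Approximation in Subpolynomial Update Time

Claude

*Autonomous unpublished manuscript*

## Abstract

The tree edit distance (TED) counts the node insertions, deletions, and relabelings that separate two ordered labeled forests. When the forests change over time, known algorithms either approximate the distance $k$ poorly or update it slowly. For $N$-node forests, subpolynomial update time has been achieved only with ratio roughly $\min(k,\sqrt N)$ [Das, Gilbert, Hajiaghayi, Kociumaka, Saha; FOCS'25]. Ratio $1+\varepsilon$ has been achieved only with update time $\tilde O_\varepsilon(k)$ [Hu, Kociumaka, Nogler, Saha; 2026].

We remove this trade-off.

- We maintain a $(1+o(1))$-approximation of TED in $N^{o(1)}$ worst-case time per update. The distance is not capped, and the adversary may be adaptive.
- Underlying this is an algorithm that computes a $(1+o(1))$-approximation in $(k+1)N^{o(1)}$ time, given tree navigation and substring equality tests.

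The algorithm follows the refinement strategy of OpenAI's approximation scheme for strings. Its main new ingredient is a rigidity property of tree alignments, which confines the search to essentially one parameter per subproblem.

## 1 Introduction

The *tree edit distance* $\mathsf{ted}(\mathbf F,\mathbf G)$ [Sel77, Tai79] is the least number of node insertions, deletions, and relabelings that turn a rooted ordered labeled forest $\mathbf F$ into $\mathbf G$. For forests of isolated nodes, it is the string edit distance (ED). Under SETH, it therefore cannot be computed exactly in truly subquadratic time [BI18], nor maintained exactly in truly sublinear update time.

Static approximation has advanced steadily. A $(1+\varepsilon)$-approximation of the distance $k$ takes $\tilde O_\varepsilon(Nk)$ time [BGHS19], and a $(3+\varepsilon)$-approximation takes truly subquadratic time [SS22]. Hu, Kociumaka, Nogler, and Saha [HKNS26] recently reached a polylogarithmic ratio in $N^{1+\delta}$ time. For strings, Mao and Rubinstein [MR26] gave a slightly subquadratic approximation scheme, and OpenAI [OAI26] has since announced one that runs in $N^{1+o(1)}$ time.

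The dynamic picture is much weaker. For strings, Kociumaka, Mukherjee, and Saha [KMS23] maintain an $N^{o(1)}$-approximation in $N^{o(1)}$ amortized time. For trees, the best ratio known with subpolynomial update time is $O(\min(k\log N,\sqrt{N\log N}))$ [DGHKS25]. The only dynamic approximation scheme, due to [HKNS26], takes $\tilde O_\varepsilon(k)$ amortized time for distances capped at $k$. That paper asks for the best possible update time and notes that beating its bound requires a static breakthrough for strings. Such a breakthrough does not suffice by itself, since a static algorithm reads the entire input even when $k$ is tiny.

> **Question:** *Can a $(1+\varepsilon)$-approximation of TED be maintained in subpolynomial time per update?*

**Our Results.** We answer this question affirmatively. Write $\tau(N)=N^{O(\log\log\log N/\log\log N)}=N^{o(1)}$.

**Theorem 1.** *Let initially empty forests $\mathbf F,\mathbf G$, with at most $N$ nodes in total, undergo $\mathrm{poly}(N)$ node edits. A randomized algorithm with worst-case update time $\tau(N)$ outputs, after every edit, a value between $\mathsf{ted}(\mathbf F,\mathbf G)$ and $(1+1/\log\log N)\,\mathsf{ted}(\mathbf F,\mathbf G)$. It is correct with high probability against an adaptive adversary.*

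Theorem 1 follows from an algorithm whose running time is governed by the distance rather than the input size.

**Theorem 2.** *Given the queries of Lemma 3.3 on forests with at most $N$ nodes in total, a randomized algorithm computes a $(1+O((\log\log N)^{-2}))$-approximation of $k=\mathsf{ted}(\mathbf F,\mathbf G)$ in $(k+1)\,\tau(N)$ time, with high probability. It does not need to know $k$.*

These queries can be supported after near-linear preprocessing of each forest separately. Theorem 2 thus also applies to any two members of a collection of forests, and it gives a static $N^{1+o(1)}$-time approximation scheme. For preprocessed strings, the time bound $(k+1)N^{o(1)}$ was obtained with ratio $N^{o(1)}$ in [BCFN22]. Our bounds are purely asymptotic, and the output is a number rather than an edit script.

## 2 Overview

If the distance is $k$, an estimate stays valid for about $\varepsilon k$ updates. Theorem 1 therefore follows from Theorem 2 by recomputing in the background (Section 8).

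To prove Theorem 2, we split $\mathbf F$ recursively into pieces (Section 4) and first compute a coarse approximation (Section 5). We then improve its ratio in passes (Sections 6 and 7).

**What we borrow.** The outline of a pass comes from [OAI26], which builds on the multiscale straightness argument of [MR26]. One averages repeated relaxations of the old estimates. On most levels of the recursion, an optimal alignment then drifts in proportion to the averaged estimate, which confines it to a narrow band. Finally, an online learner optimizes within the band, so that many levels are crossed in a single round. We do not use the theorem of [OAI26], and we prove everything we need.

From [HKNS26] we take two-interval subproblems, the partition by pairs of blocks, and the choice between sampling a matched spine node and separating the two intervals. The coarse estimate uses the shift tree of [AKO10].

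**What is new.** There are two obstacles.

First, a piece of a tree has two sides whose shifts are coupled, and proportional drift controls only their total. We cut at random nodes called *pins*. Two images of a pin are nested or disjoint, and an exchange argument then determines every shift (Section 6.2).

Second, the running time must scale with $k$. Suppose a subproblem of cost $K$ has a child of cost $D$. We can afford to evaluate the child in about $K/D$ places, but its placements form a four-dimensional set. We show that the relevant placements are essentially one-dimensional (Section 6.3). Multilevel sampling then evaluates the recursion with only a $\mathrm{poly}(\log\log N)$ overhead per level. The coarse estimate reaches time proportional to $k$ by a different route, discarding bad shifts one threshold at a time.

## 3 Preliminaries

**Parameters.** We assume that $N$ exceeds a large constant, and we set $\lambda=\lceil\log_2N\rceil$, $\ell=\lceil\log_2\lambda\rceil$, and
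$$\varepsilon=\ell^{-2},\quad q=\ell^4,\quad L=\ell^7,\quad T=\lceil\lambda/(\varepsilon L)\rceil,\quad R=\lceil\lambda^{0.8}\rceil,\quad b=\lceil\lambda^{0.01}\rceil,\quad w=b^{-2},\quad \omega=b^{-5}.$$
We write $u\lesssim v$ for $u\le\ell^{O(1)}v$. Every such factor is $b^{o(1)}$. The norm $\|\cdot\|$ is the $\ell_1$ norm.

**Frames and states.** We identify a forest with its labeled parenthesis string, in which a node $z$ occupies the *twin* positions $\mathsf l(z)<\mathsf r(z)$.

A *frame* $P$ consists of one interval of $\mathbf F$ or two disjoint ones, possibly empty. A *state* $x$ assigns a *window* of $\mathbf G$ to each interval, with the windows disjoint and in the same order. We identify $x$ with its vector of endpoints, and we call the endpoints of intervals *corners*. Let $|P|$ and $|x|$ be the total lengths, and let $s(P,x)=(|x|-|P|)/2$.

A node is *inside* a frame or state if both its positions are. It is a *spine node* of a frame if it has one position in each interval. Frames with $|P|\le2$ are *leaves*.

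An *alignment* matches nodes inside $P$ to nodes inside $x$ so that the positions of each interval are mapped into its window in increasing order. It pays $1/2$ for each unmatched position of $P$ or $x$, and $1/2$ for each matched pair of positions with different labels. Let $f(P,x)$ be the minimum cost. For the two whole strings, $f=\mathsf{ted}(\mathbf F,\mathbf G)$ [Tai79, HKNS26].

When the state changes from $y$ to $x$, a node inside $y$ is *lost* if one of its positions leaves its window. Put
$$\mathrm{pen}(y\to x)=\tfrac12(|x|-|y|)+2\cdot\#\{\text{lost nodes}\}.$$

**Fact 3.1.**

(a) $|s(P,x)|\le f(P,x)\le(|P|+|x|)/2$. In an alignment of cost $\mu$, the *shift* (target position minus source position) varies by at most $2\mu$ along each interval.

(b) $f(P,x)\le f(P,y)+\mathrm{pen}(y\to x)\le f(P,y)+2\|x-y\|$.

(c) Partition $P$ into frames $P_i$, and partition $x$ correspondingly into states $x_i$. Then $f(P,x)\le\sum_i f(P_i,x_i)$. If each node inside $P$ is inside some $P_i$, then every alignment of $(P,x)$ splits along some such partition of $x$.

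These statements follow by counting unmatched positions, deleting lost pairs, and taking unions or restrictions of alignments, respectively.

A *span* is an interval $[\mathsf l(g),\mathsf r(g)+1)$ or $[\mathsf l(g)+1,\mathsf r(g))$ for a node $g$ of $\mathbf G$. Spans are closed under twins, and any two are nested or disjoint. Non-crossing arcs form an outerplanar graph, which gives the next fact.

**Fact 3.2.** Among any $m$ disjoint blocks of positions, only $O(m)$ pairs of blocks are joined by a node, or by the two endpoints of a span.

**Lemma 3.3.** *A persistent data structure supports node edits and the following queries in $\lambda^{O(1)}$ worst-case time:*

1. *read a parenthesis and find its twin;*
2. *find a point of minimum depth in an interval;*
3. *count the spine nodes of a frame, or select one by rank;*
4. *test two fragments for equality, correctly with high probability.*

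*Proof.* Keep each string in a balanced search tree with path copying. Augment it with depth sums and prefix minima, as in [NS14], and with Karp–Rabin fingerprints [KR87]. Twins are found by searching for a given depth. The spine nodes are the nodes enclosing the gap of the frame whose depths lie in a range determined by three minimum queries. ∎

**Tables.** Our tables and random decompositions have $N^{O(1)}$ entries. An entry is computed on first request, with fresh randomness, and is then stored. By a union bound, we may assume that all high-probability events hold, including those for entries that are never requested. Real arithmetic uses $O(\lambda)$ bits, and the resulting errors are negligible.

## 4 A Hierarchical Decomposition

### 4.1 The Basic Partition

**Lemma 4.1.** *Given $\beta\ge10$ and a non-leaf frame $P$, we can partition $P$ into $O(\beta)$ frames in $\mathrm{poly}(\beta\lambda)$ time so that:*

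1. *each node inside $P$ is inside one of these frames;*
2. *each frame has length at most $\max(2,5|P|/\beta)$;*
3. *if $|P|>4\beta$, then each of their spine nodes that is not a spine node of $P$ encloses at least $|P|/\beta$ positions.*

*Proof.* We first cut the intervals of $P$ into blocks. If $|P|\le4\beta$, every position is a block. Otherwise, divide each interval into segments of length $\lceil|P|/\beta\rceil$, and cut at a point of minimum depth in each full segment. A node that encloses such a cut encloses its entire segment, which gives (3).

The nodes joining two given blocks form a chain, say from $z$ down to $z'$. They define the *context* $([\mathsf l(z),\mathsf l(z')],[\mathsf r(z'),\mathsf r(z)])$. Contexts are disjoint and closed under twins, and there are $O(\beta)$ of them by Fact 3.2.

The remaining maximal subintervals of blocks become one-interval frames, as does an empty interval of $P$. A node with both positions in one block cannot enclose a position whose twin is in another block. This gives (1). Every frame lies within two blocks, which gives (2). ∎

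### 4.2 Pins, Probes, and Actions

In Sections 6 and 7, frames carry a type. One-interval frames are *flat*, and two-interval frames are *rigid* or *loose*. A *scale* is a power of two $\kappa\ge1/2$. To *isolate* a spine node $z$ is to cut just before and just after both its positions. This splits a frame into three: the part outside $z$, the node $z$ alone, and the part enclosed by $z$.

The *children* of a non-leaf frame $P$ at scale $\kappa$ are obtained from Lemma 4.1, with $\beta=b$, as follows. The random choices are independent for distinct pairs $(P,\kappa)$.

1. If $P$ is loose, each context that meets both intervals of $P$ is declared a *group*.
2. In every other context, mark each spine node with probability $p=\min(1,\lambda^{0.9}/\kappa)$. The first and last marked nodes are *pins*, and we isolate them. The frames of the pins and the frame between them are rigid. The two remaining frames are groups. If nothing is marked, the whole context is a group.
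3. In each group with a spine node, sample $q$ uniformly random spine nodes, called *probes*, and isolate them. All frames arising from a group are loose.

There are $O(bq)$ children, and the recursion has depth $O(\lambda/\ell)$, which is less than $\lambda$. With high probability, each group of step 2 has $O(\lambda\kappa)$ spine nodes. The outer pair and the inner pair of corners of a rigid child are called *pinned pairs*.

A *half* is one interval of a loose frame, remembered together with that frame. Its children are the children of the frame that lie in this interval, together with the corresponding halves of the children that have one interval on each side. Halves of leaves are leaves.

A *piece* is a frame or a half, and an *item* is a piece other than a loose frame. The *items of* a piece are its two halves if it is a loose frame, and the piece itself otherwise. The *sub-items* of an item are the items of its children. The functions $f$ and $s$ ignore types.

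The *cuts* of a piece are the corners of its children. They form an ordered list, in which the two ends of an empty interval are distinct cuts. The *grid* of scale $\kappa$ consists of the multiples of $\rho$, the largest power of two not exceeding $\max(1,\kappa/\lambda^4)$. Rounding down to the grid moves a point by at most $\kappa/\lambda^4$.

Let $x$ be a state on the grid. A *cut vector* at $x$ maps the cuts monotonically to the grid and agrees with $x$ at the corners. A cut vector $a$ gives every child or sub-item $Y$ a state $a_Y$. The *diagonal* of $x$ moves each cut by the shift of the left corner of its interval. An *action* is a cut vector that is within $5\kappa$ of the diagonal at every cut.

## 5 A Coarse Approximation

**Proposition 5.1.** *There is a table $U$ with $f\le U\le A_0f$, where $A_0=2^{O(\ell^2)}$, whose entry $(P,x)$ can be computed in $(f(P,x)+1)2^{O(\lambda/\ell)}$ time.*

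In this section we use Lemma 4.1 with $\beta=B=2^{\ell^2}$. For a vector $\sigma$ with one shift per interval, $P+\sigma$ denotes the translated windows. These may overlap or run into unmatchable padding. Parts (a) and (c) of Fact 3.1 and the Lipschitz bound in (b) remain valid.

For a one-interval frame, let $\mathcal S_P$ contain all shifts in $[-2N,2N]$. For a two-interval frame, sample $\Theta(\lambda)$ spine nodes $z$, and let $\mathcal S_P$ contain $(\mathsf l(g)-\mathsf l(z),\mathsf r(g)-\mathsf r(z))$ for each of them and each node $g$ of $\mathbf G$.

Put $\gamma_P(\sigma)=f(P,P+\sigma)$ at leaves. For other frames, put
$$\gamma_P(\sigma)=\min_{\sigma'\in\mathcal S_P}\Big\{\sum_i\gamma_{P_i}(\sigma')+4\|\sigma-\sigma'\|\Big\},$$
where each interval of a child inherits the shift of the interval containing it. If $P=(I_1,I_2)$, the minimum also includes the *split option* $\gamma_{I_1}(\sigma_1)+\gamma_{I_2}(\sigma_2)$.

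This recursion has height $O(\lambda/\ell^2)$. The function $\gamma_P$ is $4$-Lipschitz, and $\gamma_P(\sigma)\ge f(P,P+\sigma)$ by Fact 3.1. Let $\sigma(x)$ be the shifts of the left corners in $x$.

**Lemma 5.2.** *With high probability, $\gamma_P(\sigma(x))=O(B\lambda)\,f(P,x)$.*

*Proof.* Consider an alignment of cost $\mu$ that leaves $d$ nodes inside $P$ unmatched. We show by induction on the height $h$ that $\gamma_P(\sigma(x))=O(Bh)(\mu+2d)$. This suffices, as $d\le\mu$. Leaves are handled by Fact 3.1(b).

If $P$ has two intervals and at most half of its spine is matched, unmatch the spine and use the split option. The total of $\mu+2d$ does not increase.

Otherwise, $\mathcal S_P$ contains a shift $\sigma'$ realized by the alignment: take $\sigma(x)$ for one interval, and a matched sampled node for two. Split the alignment among the children. All corner shifts are within $O(\mu)$ of $\sigma'$, so this level costs $O(B\mu)$. ∎

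**Lemma 5.3.** *For $P$ of height $h$ and any $K\in(0,\infty]$, we can compute $\hat\gamma$ with $\min(\gamma_P(\sigma),K)\le\hat\gamma\le(1+1/\lambda)^h\gamma_P(\sigma)$ in time $\lambda^{O(1)}+\min(\gamma_P(\sigma),K)\,B^{O(1)}\lambda^{O(h)}$.*

*Proof.* Write $\gamma=\gamma_P(\sigma)$, $\alpha=(1+1/\lambda)^{h-1}\le2$, and $\zeta=1/(c\lambda)$ for a large constant $c$.

We have $\gamma=0$ exactly when $f(P,P+\sigma)=0$. This holds when $P$ is closed under twins, its intervals equal their windows, and its innermost spine node (if any) is translated onto a node. We test this with Lemma 3.3. We evaluate leaves directly. Otherwise $\gamma\ge1/2$, and we return $K$ if $K<1/2$.

A *trial* with cap $K\ge1/2$ will return a value between $\min(\gamma,K)$ and $(1+O(\zeta))\alpha\gamma+O(\zeta K)$. We run trials with caps $1/2,1,2,\dots$ until a result is below its cap or the cap reaches the requested value. The last cap is $O(\min(\gamma,K))$, so the additive error becomes multiplicative. It remains to implement a trial whose recursive calls have total size $\lambda^{O(1)}K$, where the size of a call is the minimum of its value and its cap.

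The split option takes two calls. For the other options, list the *lanes* $\sigma'\in\mathcal S_P$ within distance $K$ of $\sigma$, in $\lambda^{O(1)}K$ time. The functions $g_i=\gamma_{P_i}$, for $i\le B'=O(B)$, are $8$-Lipschitz in the lane. Let $D_j=(1+\zeta)^j\zeta K/B'$. Each lane has a counter $E$, initially $B'D_1$, and is *alive* while $E\le2K$. For $j=0,1,\dots$, until $D_j\ge2K$, do the following.

- Greedily choose representatives among the alive lanes, more than $\zeta D_j/8$ apart, so that each alive lane is within that distance of one. By Fact 3.2, there are $O(\lambda K/(\zeta D_j))$ representatives.
- For each representative, sample each child with probability $\min(1,n_0D_j/K)$, where $n_0=\Theta(\lambda/\zeta^4)$. Recurse on the sampled children with cap $D_j$. Count the results that are at least $D_j$, and divide the count by the sampling probability.
- Add this estimate, multiplied by $D_{j+2}-D_{j+1}$, to the counters of the represented lanes.

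At a represented lane, a sampled child is counted if $g_i\ge D_{j+1}$, and only if $g_i\ge(1-2\zeta)D_j/\alpha$. We claim that, at the start of step $j$, every alive lane satisfies
$$\sum_i\min(g_i,D_{j+1})-\zeta K\ \le\ E\ \le\ (1+O(\zeta))\alpha\sum_ig_i+O(\zeta K).$$
Indeed, the left inequality gives $\sum_i\min(g_i,D_j)\le3K$ at a representative, so at most $6K/D_j$ children can be counted there. By Chernoff bounds, the sampling error is at most $\zeta^2K/D_j$. These errors contribute at most $\zeta K$ over all steps, and summing over the thresholds proves the claim. The right inequality also holds for a lane when it dies.

We return the minimum of the split estimate, $K$, and $E+\zeta K+4\|\sigma-\sigma'\|$ over all lanes. The calls for one representative have total size $O(n_0D_j)$ with high probability, so all calls together have size $\lambda^{O(1)}K$. ∎

Proposition 5.1 follows by taking $U(P,x)=\hat\gamma+2\|x-(P+\sigma(x))\|$, where $\hat\gamma$ is computed for $\sigma(x)$ with $K=\infty$.

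## 6 Rigidity of Near-Optimal Actions

In this section and the next, we are given a table $U$ with $f\le U\le Af$, where $1+\varepsilon\le A\le A_0$. We may assume that $U\le(|P|+|x|)/2$ and that $U=f$ at leaves. Set
$$Q=\lambda^5A_0=2^{O(\ell^2)},\qquad A'=\max(A/2,1+\varepsilon).$$

### 6.1 An Almost Subadditive Table

Let $U^{(0)}=U$. For a non-leaf item $X$, let $U^{(r+1)}(X,x)$ be the minimum of $U^{(r)}(X,x)$ and all sums
$$\sum_Y\big(U^{(r)}(Y,y_Y)+\mathrm{pen}(y_Y\to a_Y)\big)$$
over the sub-items $Y$. Here we range over all scales $\kappa\in[U(X,x)/Q,\,Q\,U(X,x)]$, all cut vectors $a$ at $x$, and all grid states $y_Y$, with every coordinate within $Q\kappa$ of the diagonal of $x$. Leaves keep their values.

Define $V=\frac1R\sum_{r<R}U^{(r)}$ on items and $V=U$ on loose frames. By Fact 3.1, $f\le V\le U$.

**Lemma 6.1.** *For every scale $\kappa\ge U(X,x)/Q$ and all $a$, $y_Y$ as above,*
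$$V(X,x)\le\sum_Y\big(V(Y,y_Y)+\mathrm{pen}(y_Y\to a_Y)\big)+U(X,x)/R+\kappa/Q.$$

*Proof.* If $\kappa>Q\,U(X,x)$, the last term alone suffices, because the sum is at least $f(X,x)\ge0$. Otherwise, average the defining inequality of $U^{(r+1)}$ over $r<R$. The left side averages to at least $V-U/R$. ∎

### 6.2 Regular Actions

Fix a non-leaf piece $X$, a *budget* $K>0$, and an *admissible* scale, meaning that $K/(8A)\le\kappa\le\lambda^2K$. Fix also a *slope* $\theta$, with $|\theta|\le1/(1+\varepsilon)$, for each item of $X$. Put $\eta=\omega K$, which exceeds the rounding error $\kappa/\lambda^4$.

An action *anchors* a pair of cuts if it maps them to the endpoints of a span, rounded down to the grid.

**Definition 6.2.** An action $a$ at $x$ is *regular* if each item $X^\circ$ of $X$, with slope $\theta$ and sub-items $Y$, satisfies:

- **(R1)** $U(X^\circ,x)\le4\lambda^{0.2}K$ and $\sum_YV(Y,a_Y)\le V(X^\circ,x)+\eta$;
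- **(R2)** $\sum_Y|s(Y,a_Y)-\theta V(Y,a_Y)|\le\eta$;
- **(R3)** every pinned pair is anchored at a span of length at least $50\kappa$.

Let $a,a'$ be regular actions at states $x,x'$ with $\|x-x'\|\le wK$. For a cut $c$, let $\delta(c)=|a(c)-a'(c)|$. A *region* is a frame that is a union of sub-items of one item.

**Lemma 6.3 (Exchange).**

(a) *Suppose the interval $H$ between cuts $c,c'$ is a region. Let $o$ be the number of positions of $a'(H)$ outside the corresponding window of $x$, plus the symmetric quantity for $a(H)$ and $x'$. Then $\delta(c')\lesssim\delta(c)+o+\eta$.*

(b) *Suppose two corners of a region $H$ form a pinned pair, and $\delta\le\xi$ at its other corners. Suppose also that each interval of $X$ containing a cut of that pair contains some cut with $\delta\le\xi$. Then $\delta\lesssim\xi+\eta$ at both cuts of the pair.*

*Proof.* Let $J,J'$ be the states of $H$ under $a,a'$. Let $v,v'$ be the corresponding sums of $V$ over the sub-items in $H$. By (R2),
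$$\big|\tfrac12(|J|-|J'|)-\theta(v-v')\big|\le2\eta.\tag{1}$$

Apply Lemma 6.1 at $x$, with $y_Y=a'_Y$ in $H$ and $y_Y=a_Y$ elsewhere, and with a cut vector $a''$ chosen below. Each $a''(c)$ will lie between $a(c)$ and $a'(c)$, so all coordinates are in range. The error term of Lemma 6.1 is at most $\eta$. Together with (R1), we get
$$v\le v'+\tfrac12(|J|-|J'|)+2n+2\eta,\tag{2}$$
where $n$ is the total number of lost nodes. We consider two choices of $a''$.

*Clipping inside.* Keep $a$ outside $H$ and at the corners of $H$. At the other cuts, clamp $a'$ to $J$. Every lost node is inside $J'$ and has a position in $J'\setminus J$, where the difference is taken interval by interval.

*Clipping outside.* This applies when $H$ is one interval and $J\cap J'\neq\emptyset$. Let $J^*$ be the part of $J\cup J'$ within the window of $x$. Give $H$ the window $J^*$, clamp $a'$ to $J^*$ within $H$, and push the other cuts of $a$ out of the interior of $J^*$. Apart from at most $o$ nodes, every lost node has a position in $J^*\setminus J$ and none in $J$.

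For (a), let $O$ be the part of $J'\setminus J$ within the window of $x$. Up to $o$ exceptions, a node with exactly one position in $O$ is lost by the first choice only if its twin is in $J$, and by the second only if it is not. A node with both positions in $O$ is lost at most twice in total. One of the two choices therefore has $n\le|O|/2+o$. If $J\cap J'=\emptyset$, the first choice has this property.

Hence (2) and its symmetric version give
$$|v-v'|\le\tfrac12|J\triangle J'|+O(o+\eta)\le\tfrac12(\delta(c)+\delta(c'))+O(o+\eta).$$
Substituting into (1), we obtain $\delta(c')-\delta(c)\le|\theta|(\delta(c)+\delta(c'))+O(o+\eta)$. This proves (a), since $1-|\theta|\ge\varepsilon/2$.

For (b), consider the two spans at which $a$ and $a'$ anchor the pair. If they are disjoint, both cuts have $\delta\ge49\kappa$. Along one interval of $X$, the value of $\delta$ varies by at most $20\kappa$, because $a$ and $a'$ are actions. Thus $\delta\le2\xi$ at the pair.

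If the spans are nested, let $r$ be the size of their difference. Up to errors of $O(\xi+\eta)$, both $\big||J|-|J'|\big|$ and the sum of the two displacements equal $r$. The difference of the spans is closed under twins. Clipping inside therefore loses at most $r/2+O(\xi+\eta)$ nodes when $J'$ corresponds to the larger state, and $O(\xi+\eta)$ nodes otherwise. In both cases, (2) gives $v-v'\le r/2+O(\xi+\eta)$, and the same holds symmetrically. Now (1) gives $r\le|\theta|r+O(\xi+\eta)$, as required. ∎

**Corollary 6.4.** *Every cut satisfies $\delta\lesssim\|x-x'\|+\eta$.*

*Proof.* For a pinned pair, apply (b) to the region consisting of everything between its two cuts. The other corners of this region, if any, are corners of $X$.

For any other cut, move left to the nearest cut that is pinned or is a corner of $X$. The interval traversed contains no part of a rigid child, so it is a region. Apply (a) with $o=O(\|x-x'\|)$. ∎

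### 6.3 Cells and Their Children

A *cell* consists of a piece $X$, a budget $K$, an admissible scale $\kappa$, slopes as above, and a set $\mathcal X$ of grid states of diameter at most $wK$ on which $f\le K$. Let $\mathcal A$ be the set of regular actions at the states of $\mathcal X$. By Corollary 6.4, any two of them differ by at most some $\Delta\lesssim wK$ at each cut.

The *parts* of the cell are the children of $X$ and the halves of those children that are loose frames. For a part $Y$, put
$$\mathcal X_Y=\{a_Y:a\in\mathcal A\},\qquad K_Y=\min_{y\in\mathcal X_Y}V(Y,y)+2\operatorname{diam}\mathcal X_Y .$$
Then $f\le K_Y$ on $\mathcal X_Y$.

The cell is *idle* if any of the following holds:

- $X$ is a leaf, or a loose frame with more than $\lambda^{0.2}K$ spine nodes;
- $\mathcal A=\emptyset$;
- the values $K_Y$ of the children sum to more than $7K$.

Consider a cell that is not idle. All children are *eligible*, and a half $Y'$ of a loose child $Y$ is eligible if $K_{Y'}\le5K_Y$. The eligible parts thus have total budget $O(K)$.

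If $Y$ is a loose frame, let $\mathcal X^*_Y$ contain only the states $a_Y$ for which $a$ anchors the outer corners of some probe in the group of $Y$. For other parts, let $\mathcal X_Y^*=\mathcal X_Y$. Tile the state space of $Y$ by cubes of side $wK_Y/4$.

An eligible part $Y$ is *live* if $K_Y\ge\max(1/2,K/b^{1.5})$ and $\mathcal X_Y^*$ meets at most $\Gamma K/K_Y$ cubes. Here $\Gamma=\ell^{O(1)}$ is fixed by the next lemma. For a live part, $\Delta$ is negligible compared to $K_Y$, so $K_Y\le2V(Y,y)$ for every $y\in\mathcal X_Y$.

**Lemma 6.5 (Covering).** *The eligible parts that have $K_Y\ge1/2$ and are not live have total budget at most $K/L^2$.*

*Proof.* A *bundle* is a flat child, a rigid child, or a group (restricted to $X$ if $X$ is a half). Each bundle contains $O(q)$ parts. Fix $a^0\in\mathcal A$.

Let $H$ be an interval of a non-rigid bundle. Put $E_H=0$ if $a^0(H)$ is at distance at least $2\Delta$ from both ends of its window, and $E_H=\min(|a^0(H)|,\Delta)$ otherwise. The intervals $a^0(H)$ are disjoint, so $\sum_HE_H\le12\Delta$. We claim that any two actions in $\mathcal A$ and any two cuts $c,c'$ in $H$ satisfy
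$$\delta(c')\lesssim\delta(c)+E_H+\eta.\tag{3}$$
In the first case, this is Lemma 6.3(a) with $o=0$. If $E_H=\Delta$, it is trivial. In the remaining case, (R2) and $V\le(|P|+|x|)/2$ give
$$\big||a(H)|-|H|\big|\le|\theta|(|a(H)|+|H|)+2\eta\qquad\text{for all }a\in\mathcal A.$$
Thus $|a(H)|\lesssim|H|+\eta\lesssim E_H+\eta$. This implies (3), because $\delta(c')\le\delta(c)+|a(H)|+|a'(H)|$.

For a bundle $\mathcal B$, let $K_{\mathcal B}$ be the total budget of its eligible parts. Let $E_{\mathcal B}$ be the sum of its values $E_H$, which is zero for a rigid child. Discard:

- parts with $K_Y<K/b^{1.5}$;
- bundles with $E_{\mathcal B}>48L^2\Delta K_{\mathcal B}/K$;
- parts with $K_Y<K_{\mathcal B}/(c_0qL^2)$, for a large constant $c_0$.

Each rule removes a total budget of at most $K/(4L^2)$. For a remaining part $Y$, put $\xi=wK_Y$. Then $\eta\le\xi$ and $E_{\mathcal B}\lesssim\xi$.

We classify the actions that define $\mathcal X^*_Y$, using blocks of $\mathbf G$ of length $\xi$.

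- For a flat child or a half, record the block containing the image of its left corner. By (3), this determines the state up to distance $\lesssim\xi$.
- For a rigid child, record the blocks containing the ends of the span at which its outer pair is anchored. Lemma 6.3(b) then determines the inner pair up to distance $\lesssim\xi$.
- For a loose frame, record an anchored probe and the blocks containing the ends of its span. Applying (3) to both intervals of the group determines the state up to distance $\lesssim\xi$.

By Fact 3.2, there are $O(q(1+\Delta/\xi))\lesssim K/K_Y$ classes. The states of each class meet $\ell^{O(1)}$ cubes. Hence $Y$ is live for a suitable $\Gamma$. ∎

For each live part $Y$, each cube meeting $\mathcal X_Y^*$, and each scale $\kappa'\le\kappa$ admissible for $K_Y$, we define a *child cell*. It has piece $Y$, budget $K_Y$, scale $\kappa'$, and the states of $\mathcal X^*_Y$ in that cube. Each of its items inherits the slope of the item of $X$ that contains it.

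The child cells of any one part have total budget $\lesssim K$. This is the bound that makes the running time proportional to the distance.

## 7 Refining the Approximation

**Proposition 7.1.** *The table $U'$ constructed below satisfies $f\le U'\le(A'+O(\varepsilon A))f$ with high probability.*

### 7.1 The Algorithm

We use the following instance of optimistic exponential weights [SL14].

**Lemma 7.2.** *Let $\Lambda_0\ge\Lambda_1\ge\dots\ge\Lambda_T\ge0$ be vectors with $n$ coordinates, each satisfying $\max\Lambda_t-\min\Lambda_t\le D$. From $\Lambda_0,\dots,\Lambda_{t-1}$ one can compute a distribution $p_t$ such that, for every coordinate $a$,*
$$\sum_{t=1}^T\langle p_t,\Lambda_t\rangle\le\sum_{t=1}^T\Lambda_t(a)+\Lambda_0(a)/L+LD\ln n.$$

*Proof.* Let $\nu=1/(LD)$, $m_t=\min(\Lambda_{t-1}-\Lambda_t)\ge0$, and $d_t=\Lambda_{t-1}-\Lambda_t-m_t\in[0,2D]^n$. Put
$$u_t=\exp\Big(-\nu\sum_{j=1}^t(\Lambda_j+d_j/L)\Big),$$
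coordinatewise. Let $p_t$ be $u_{t-1}e^{-\nu\Lambda_{t-1}}$ divided by its norm $M_t$. Jensen's inequality gives $\|u_{t-1}\|\ge M_te^{\nu\langle p_t,\Lambda_{t-1}\rangle}$. Since $e^{(1-1/L)z}\le1+z$ for $0\le z\le2/L$, we also have
$$\|u_t\|=M_te^{\nu m_t}\langle p_t,e^{(1-1/L)\nu d_t}\rangle\le M_te^{\nu\langle p_t,\Lambda_{t-1}-\Lambda_t\rangle}.$$
Therefore $\|u_t\|\le\|u_{t-1}\|e^{-\nu\langle p_t,\Lambda_t\rangle}$. Multiply over $t$, and use $\|u_0\|=n$, $\|u_T\|\ge u_T(a)$, and $\sum_td_t(a)\le\Lambda_0(a)$. ∎

**Top cells.** Suppose every item of $X$ satisfies $V>(1+\varepsilon)|s|$ at $x$. For each scale that is admissible for $K=V(X,x)$ and has $x$ on its grid, we form a *top cell*. It has budget $K$, state set $\{x\}$, and slopes $\theta=s/V$. We generate child cells down to $L-1$ levels below it. Cells on that last level get no child cells.

We now define tables $W_t$ on pieces and $\hat Z_t$ on cells for rounds $t\le T$. Initially, $W_{-1}=W_0=V$, and $\hat Z_0(C,\cdot)$ is the budget of $C$.

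**Cell values.** Let $C$ be a non-idle cell with piece $X$ and budget $K$. For a part $Y$ and $y\in\mathcal X_Y$, define
$$\psi_t(Y,y)=\min\{K_Y,\ W_{t-1}(Y,y),\ Z_t(C',y)\},$$
where $C'$ ranges over the child cells of $Y$ that contain $y$. If $Y$ is a loose frame, the minimum also includes the sum of $\psi_t$ over its two halves. Summing over the children $Y$ of $X$, put
$$\varphi_t(Y,y)=\min_{y'\in\mathcal X_Y}\{\psi_t(Y,y')+2\|y-y'\|\},\qquad\Lambda_t(a)=\sum_Y\varphi_t(Y,a_Y).$$
Let $\hat\psi_t$ and $\hat\Lambda_t$ be the same quantities with $\hat Z_t$ in place of $Z_t$.

For $x\in\mathcal X$, let $p_t$ be the distribution that Lemma 7.2 gives on the regular actions at $x$, for the losses $\hat\Lambda_0,\dots,\hat\Lambda_{t-1}$ and $D=K/b^3$. Set
$$Z_t(C,x)=\min\{\hat Z_{t-1}(C,x),\ W_{t-1}(X,x),\ \langle p_t,\Lambda_t\rangle\}.$$
The last term is omitted if $C$ is idle or if $x$ has no regular action.

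The ideal value $Z_t$ is never computed exactly. Instead, we store an estimate satisfying
$$Z_t\le\hat Z_t\le\min(\hat Z_{t-1},\ Z_t+K/\lambda^2),\tag{4}$$
which Lemma 7.6 provides.

The losses $\hat\Lambda_t$ are non-increasing in $t$, at most $7K$, and at least $\Lambda_t$. By Corollary 6.4 and the Lipschitz property of $\varphi_t$, they vary by $\lesssim b\eta$ over the regular actions at $x$, which is less than $D$. There are $\lambda^{O(bq)}$ actions. Lemma 7.2 and (4) therefore give, for every regular action $a$ at $x$ in a non-idle cell,
$$\sum_{t=1}^T\hat Z_t(C,x)\le\sum_{t=1}^T\sum_Y\hat\psi_t(Y,a_Y)+O(K/L).\tag{5}$$

**Table values.** We keep $W_t(X,x)=V(X,x)$ if $X$ is a leaf, if $V(X,x)=0$, or if $X$ is a loose frame with more than $\lambda^{0.2}V(X,x)$ spine nodes. Otherwise, $W_t(X,x)$ is the minimum of:

- $W_{t-1}(X,x)$;
- the sum of $W_{t-1}$ over the two halves, if $X$ is a loose frame;
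- $\sum_YW_{t-1}(Y,a_Y)$ over the children $Y$, for each scale admissible for $V(X,x)$ and each action $a$ at $x$;
- $\hat Z_t(C,x)$, for each top cell $C$ of $(X,x)$.

By Fact 3.1, all these values are upper bounds on $f$.

**Output.** To compute $U'(P,x)$, regard $P$ as flat or rigid. Take the minimum of $U(P,x)$ and $W_T(P,\bar x)+2\|x-\bar x\|$, where $\bar x$ is $x$ rounded down to the grid of a scale in $[U(P,x)/Q,\,2U(P,x)]$. We take the minimum over $\Theta(\lambda)$ independent copies of the whole construction.

### 7.2 The Comparison Tree

Fix $(P,x)$ with $f(P,x)>0$. Let $\kappa$ be the least scale that is at least $f(P,x)$, let $\bar x$ be the corresponding rounded state, and let $\mu=f(P,\bar x)$. Rounding changes $f$ by a factor $1\pm O(\lambda^{-4})$. It thus suffices to show that one copy satisfies $W_T(P,\bar x)\le(A'+O(\varepsilon A))\mu$ with probability at least $1/3$.

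For the analysis, we build a tree $\mathcal T$. A vertex $u$ has a frame, a state, an alignment of cost $\mu_u$, and a scale $\kappa_u$. The root carries an optimal alignment of $(P,\bar x)$ and the scale $\kappa$. A vertex is *terminal* if its frame is a leaf, if $\mu_u=0$, or if its frame is loose with more than $\lambda^{0.2}\mu_u$ spine nodes.

At any other vertex, split the alignment among the children at scale $\kappa_u$. Choose the cuts so that each matched pin or probe receives exactly the two positions of its image. Round the cuts down to the grid, and drop the matched pairs that leave their windows. This defines a cut vector $a_u$ and the children of $u$. The scale of a child is the least scale that is at least its cost, capped at $\kappa_u$.

Rounding adds at most $\kappa_u/\lambda^3$ to the cost. Hence $\kappa_u/3\le\mu_u\le2\kappa_u$ whenever $\mu_u>0$, and $a_u$ is an action. The total cost added in all of $\mathcal T$ is $O(\mu/\lambda^2)$.

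The *pieces of $\mathcal T$* are its frames and their halves. We omit their states from the notation. For such a piece $X$, let $\mu(X)$ be the cost paid on its intervals. Let $e(X)$ be the number of matched spine nodes of the frame if $X$ is a half, and $0$ otherwise. Then
$$|s(X)|\le\mu(X),\qquad |s(X)|+e(X)\le f(X)\le\mu(X)+e(X).\tag{6}$$
The lower bound on $f$ holds because, once the halves are separated, $e(X)$ positions of the interval and $e(X)$ positions of its window cannot be matched.

An *antichain* is a set of pieces none of which contains or lies below another. Its total cost is at most $(1+O(\lambda^{-2}))\mu$.

A node of $\mathbf F$ is *faulty* at $u$ if it is unmatched there or its image encloses fewer than $50\kappa_u$ positions. A vertex *fails* if it has a faulty pin. It also fails if one of its groups has more than an $\varepsilon$-fraction of its spine matched but no matched probe. If $u$ does not fail, then $a_u$ satisfies (R3).

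**Lemma 7.3.** *With probability at least $1/2$, both of the following hold:*

(a) *only $O(\lambda^{0.11}\mu)$ nodes of $\mathbf F$ are spine nodes of loose frames of $\mathcal T$;*

(b) *the failed vertices have total cost $O(\lambda^{0.91}\mu)$.*

*Proof.* The tree $\mathcal T$ does not depend on $V$, and each vertex uses fresh randomness. By Markov's inequality, it suffices to bound expectations. Note that $\sum_u\kappa_u=O(\lambda\mu)$ over the non-terminal vertices.

In step 2 of Section 4.2, a context puts at most $2(1-p)/p\le2\kappa_u/\lambda^{0.9}$ spine nodes into groups in expectation. Each vertex has $O(b)$ contexts. This proves (a).

The probes at a vertex fail with probability $O(b)e^{-\varepsilon q}\le1/\lambda$, which contributes $O(\mu)$ to (b).

For the pins, call a node *exposed* at $u$ if step 2 at $u$ makes it a pin or a spine node of a group. Each node is exposed at most once. A node is exposed whenever no node above it, or no node below it, is marked. Therefore
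$$\Pr[z\text{ is a pin}]\le2p\,\Pr[z\text{ is exposed}].$$
Since $\mu_up\le2\lambda^{0.9}$, it remains to show that only $O(b\mu)$ nodes are faulty when they are exposed.

At most $2\mu$ nodes are ever unmatched. The images of the spine nodes of the root are nested, so only $O(\kappa)$ of them enclose fewer than $50\kappa$ positions.

Any other exposed node $z$ first became a spine node when the frame $P'$ of some vertex $u'$ was partitioned. If $|P'|\ge100b\kappa_{u'}$, then $z$ encloses at least $100\kappa_{u'}$ positions by Lemma 4.1. Its image encloses at least $96\kappa_{u'}$ positions by Fact 3.1(a), so $z$ is not faulty while it is matched. Otherwise, $|P'|<300b\mu_{u'}$. The topmost frames of this kind form an antichain, so they contain $O(b\mu)$ nodes in total. ∎

We assume from now on that the conclusions of Lemma 7.3 hold.

### 7.3 Accuracy

We walk down $\mathcal T$ from the root. A visited piece $X$, belonging to a vertex $u$, is *final* if one of the following holds:

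1. $u$ is terminal;
2. $\mu(X)\le e(X)+\kappa_u/\lambda^2$;
3. $V(X)\le A'\mu(X)$, or $X$ is reached as a part of a cell and $K_X\le A'\mu(X)$.

Its *value* is $V(X)$, or $\min(V(X),K_X)$ if it is reached as a part.

A non-final loose frame is *split*, and we visit its halves, in either of two cases: at most an $\varepsilon$-fraction of the spine of its group is matched, or one of its halves has $V\le(1+\varepsilon)|s|$. Every other non-final piece is *expanded*, and we visit its children.

By (6), a non-final piece has $A\mu(X)/2<V(X)\le2A\mu(X)$. Every item of an expanded piece has $V>(1+\varepsilon)|s|$.

**Lemma 7.4.** *The final pieces have total value at most $(A'+O(\varepsilon A))\mu$.*

*Proof.* We first bound the number of matched spine nodes in split frames. A group that causes splits of the first kind has at most $2\varepsilon$ times as many matched as unmatched spine nodes. All its frames are final or split, so these groups have disjoint spines. They contribute $O(\varepsilon\mu)$.

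In a split of the second kind, (6) gives $e\le\varepsilon\mu(Y)$ for a half $Y$ that is final. These splits also contribute $O(\varepsilon\mu)$. Thus $\sum e(X)=O(\varepsilon\mu)$ over all final pieces.

The final pieces form an antichain, and we bound their values case by case.

- In case 3, the value is at most $A'\mu(X)$.
- In case 2 with $u$ non-terminal, it is at most $A(2e(X)+\kappa_u/\lambda^2)$.
- At a leaf, it is at most $\mu(X)+e(X)$. If $\mu_u=0$, it is at most $Ae(X)$.
- At a terminal loose frame with $m>\lambda^{0.2}\mu_u$ spine nodes, it is at most $Am/\lambda^{0.2}$ for the frame. It is at most $2Ae(X)$ for a half, since $e(X)\ge m-\mu_u\ge\mu_u$.

Summing these bounds and using Lemma 7.3(a) completes the proof. ∎

Each non-final piece is visited in *table mode*, where we bound $\sum_{t=1}^TW_t(X)$, or in *cell mode*, where we bound $\sum_{t=1}^T\hat Z_t(C,x)$ for a cell $C$ of scale $\kappa_u$ containing its state $x$. The root starts in table mode. The rules are as follows.

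- **Table mode.** A split frame passes to $W_{t-1}$ of its halves. An expanded piece whose depth is divisible by $L$ enters its top cell. Any other expanded piece passes to $W_{t-1}$ of its children, using $a_u$.
- **Cell mode, when $u$ does not fail and $a_u$ is regular.** Apply (5) with $a_u$, replacing each split child by its halves. A non-final live part continues in the child cell that contains its state, unless we are on the last level of cells. Every other non-final part passes to $W_{t-1}$.
- **Cell mode otherwise.** Call $X$ *irregular*. It passes to $W_{t-1}(X)$ and then, in table mode, to $W_{t-1}$ of its children.

A final piece contributes at most $T$ times its value. For a non-final piece $Y$,
$$\sum_{t=1}^TW_{t-1}(Y)\le\sum_{t=1}^TW_t(Y)+2A\mu(Y).$$
We call the last term a *delay*, and we continue with $Y$ in table mode.

We check that these moves are available. A visited cell has $A\mu(X)/2<K\le2V(X)\le4A\mu(X)$. Together with the negation of case 2, this makes $\kappa_u$ admissible. The first condition of (R1) holds, because $u$ is not terminal. The children satisfy $\sum_YV(Y)\le2A\mu(X)\le4K$, so the cell is not idle when $a_u$ is regular.

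A non-final half $Y'$ of a non-final child $Y$ has $V(Y')\le2A\mu(Y)\le4K_Y$, so it is eligible. A loose child that is expanded belongs to a group with a matched probe, since $u$ does not fail. Its state therefore lies in $\mathcal X_Y^*$.

**Lemma 7.5.** *The irregular pieces have total cost $O(\lambda^{0.91}\mu)$.*

*Proof.* Lemma 7.3(b) handles the failed vertices. It remains to treat violations of (R1) and (R2).

The items of $\mathcal T$ form a tree under the sub-item relation. By (6) and Lemma 7.3(a), the sum of $U$ over any antichain of items is at most $S=O(A\lambda^{0.11}\mu)$.

For a non-terminal item $X$, put $\mathrm{err}(X)=U(X)/R+\kappa_u/Q$. These terms sum to $O(\lambda^{0.2}S)$. Let $\Psi(X)$ be the Euclidean length of the vector $\mathbf v(X)=(s(X),V(X))$. Summing over the sub-items $Y$ of $X$, define
$$\mathrm{def}(X)=\sum_YV(Y)-V(X)+\mathrm{err}(X),\qquad\mathrm{gap}(X)=\sum_Y\Psi(Y)-\Psi(X)+\mathrm{err}(X).$$
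We have $U(X)\le4A\lambda^{0.2}\kappa_u$, so Lemma 6.1 applies with $y_Y=(a_u)_Y$ and shows that $\mathrm{def}\ge0$. Since $s$ is additive, $\mathrm{gap}\ge0$ as well. Both quantities telescope, so each sums to $O(\lambda^{0.2}S)$.

Let $X_0$ be an item of a visited top cell, with slope $\theta$, and let $\mathbf e=\mathbf v(X_0)/\Psi(X_0)$. Let $G(X_0)$ be the total gap in the $L$ levels starting at $X_0$. For $j\le L$, let $\mathcal F_j$ consist of the items $j$ levels below $X_0$ and the terminal items above that level. Telescoping gives
$$\sum_{Y\in\mathcal F_j}\big(\Psi(Y)-\langle\mathbf e,\mathbf v(Y)\rangle\big)\le G(X_0).$$
Each summand is at least $(s(Y)-\theta V(Y))^2/(4\Psi(Y))$, because $1-\cos\alpha\ge\frac12\sin^2\alpha$ and $|\theta|\le1$. Applying Cauchy–Schwarz over all $X_0$, $j$, and $Y$, we get
$$\sum|s(Y)-\theta V(Y)|\le2\sqrt{O(\lambda S)\cdot L\cdot O(\lambda^{0.2}S)}\lesssim\lambda^{0.6}S.$$

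A piece that violates (R1) or (R2) contributes more than $\omega K>\omega A\mu(X)/2$ to $\sum\mathrm{def}$ or to this last sum. Such pieces therefore have total cost $\lesssim\lambda^{0.6}S/(\omega A)=O(\lambda^{0.76}\mu)$. ∎

*Proof of Proposition 7.1.* The visited pieces at each depth have total cost $O(\mu)$. The error terms of (5) thus sum to $O(A\lambda\mu/L)$. The same bound holds for the delays at depths divisible by $L$.

Every other delay occurs fewer than $L$ levels below an irregular piece or a non-final part that is not live, or at such a piece itself. A non-final part has $K_Y>A\mu(Y)/2$ and $K_Y\ge1/2$. By Lemma 6.5, the non-final parts that are not live have total cost $O(\lambda\mu/L^2)$. With Lemma 7.5, these delays sum to
$$O(AL)\,(\lambda^{0.91}+\lambda/L^2)\,\mu=O(A\lambda\mu/L).$$
Finally, $W_t$ is non-increasing in $t$, so Lemma 7.4 yields
$$T\,W_T(P,\bar x)\le\sum_{t=1}^TW_t(P,\bar x)\le T(A'+O(\varepsilon A))\mu+O(A\lambda\mu/L).$$
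Since $T\ge\lambda/(\varepsilon L)$, the claim follows. ∎

### 7.4 Running Time

We obtain (4) by nested multilevel Monte Carlo sampling, in the spirit of [Gil08, SW23].

**Lemma 7.6.** *Given access to earlier rounds, $Z_t(C,\cdot)$ can be approximated within $K/(2\lambda^2)$ with high probability. The cells visited $j$ levels below $C$ have total budget at most $\lambda^{O(1)}\ell^{O(j)}K$, counted with multiplicity.*

*Proof.* Write $\langle p_t,\Lambda_t\rangle=\sum_YF_Y$, where $F_Y=\sum_ap_t(a)\varphi_t(Y,a_Y)\in[0,K_Y]$. The term $F_Y$ depends on round $t$ only through the child cells of $Y$ and of its halves. Their budgets are at most $5K_Y$ each and $\lesssim K$ in total. An error of $\xi$ in their values changes $F_Y$ by at most $2\xi$.

We define estimates $Z^{[i]}(C,\cdot)$, intended to have error at most $2^{-i}K$. Each is drawn once and then reused. A cell without child cells is evaluated exactly. Otherwise, let $F_Y^{[0]}=0$, and for $r\ge1$ compute $F_Y^{[r]}$ from the estimates $Z^{[r+4]}$ of the child cells. If these estimates are accurate, then $|F^{[r]}_Y-F_Y|\le2^{-r}K_Y$.

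For $r=1,\dots,i+4$, estimate $\sum_Y(F_Y^{[r]}-F_Y^{[r-1]})$ from $n_1 4^{i+4-r}$ children, sampled with probabilities proportional to $K_Y$. The same samples serve all states of $C$. Add these estimates, and use the sum in place of $\langle p_t,\Lambda_t\rangle$.

Truncating at $r=i+4$ costs at most $\frac7{16}2^{-i}K$. A reweighted sample has magnitude at most $21\cdot2^{-r}K$. By Hoeffding's inequality, the total sampling error is at most $2^{-i}K/2$, except with probability $O(i)e^{-\Omega(n_1/i^2)}$.

There are $b^{O(L)}$ cells below $C$, each with $Q^{O(1)}$ states. Starting from $i=O(\ell)$, all indices remain $O(L)$. Hence some $n_1=\ell^{O(1)}$ makes all estimates accurate simultaneously with probability at least $2/3$.

Let $M_j(i)K$ bound the budget visited $j$ levels below $C$. Then $M_0(i)=1$, and
$$M_j(i)\lesssim\sum_{r\le i+4}4^{i-r}M_{j-1}(r+4).$$
Thus $M_j(i)\le4^i\ell^{O(j)}$. We take $i=\lceil\log_2(2\lambda^2)\rceil$ and return the median of $O(\lambda)$ repetitions. ∎

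Adding $K/(2\lambda^2)$ and taking the minimum with $\hat Z_{t-1}$ gives (4).

*Proof of Theorem 2.* Start from Proposition 5.1 and apply Proposition 7.1 repeatedly. After $O(\ell^2)$ passes, the ratio is $1+O(\varepsilon)$. We evaluate the last table on the two whole strings.

Order the tables $U^{(r)}$, $V$, $\hat Z_t$, $W_t$, and $U'$ of all passes into *stages*. There are $O(\ell^2(R+T))=O(\lambda/\ell^3)$ stages. The *size* of an entry is $f+1$, or the budget in the case of a cell. The *height* of a piece is the least $h$ such that its frame has length at most $2(b/5)^h$. Heights are $O(\lambda/\ell)$, and they decrease from a piece to its children.

Evaluating an entry of size $z$ other than $\hat Z_t$, or visiting one cell of budget $z$ in Lemma 7.6, requests $Q^{O(1)}$ distinct entries of earlier stages. These entries have no greater height, and their sizes are at most $Q^{O(1)}z$. To see this, note that all coordinates lie on a grid of spacing at least $z/Q^{O(1)}$ and within $Q^{O(1)}z$ of the diagonal, so Fact 3.1 applies. Separating the halves of a loose frame raises $f$ by at most twice its number of spine nodes. We do so only when that number is at most $Q^{O(1)}z$.

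The remaining work is to enumerate $Q^{O(bq)}=2^{O(\lambda/\ell)}$ cut vectors and choices of states, and to scan $Q^{O(1)}z$ positions for each. The scans find the pins, count lost nodes, and test anchoring.

Let $\mathsf C(i,h)$ bound the time per unit size at stage $i$ and height $h$. Proposition 5.1 gives $\mathsf C(0,h)\le2^{O(\lambda/\ell)}$. By Lemma 7.6, for some constant $c$,
$$\mathsf C(i,h)\le Q^c\sum_{j\le\min(L,h)}\ell^{cj}\big(\mathsf C(i-1,h-j)+2^{O(\lambda/\ell)}\big).$$
By induction, $\mathsf C(i,h)\le(4LQ^c)^i\,\ell^{ch}\,2^{O(\lambda/\ell)}$. We have $\log Q=O(\ell^2)$, $i=O(\lambda/\ell^3)$, and $h=O(\lambda/\ell)$. The bound is therefore $2^{O(\lambda\log\ell/\ell)}=\tau(N)$. The requested entry has size $k+1$. ∎

## 8 The Dynamic Algorithm

We finish by periodic recomputation, a technique familiar from dynamic matching [GP13].

*Proof of Theorem 1.* Maintain both forests with Lemma 3.3. Let $\tau$ be such that the algorithm of Theorem 2 takes at most $(k+1)\tau$ steps.

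At each update, advance the pending run of that algorithm, if there is one, by $\lceil10\tau/\varepsilon\rceil$ steps. If no run is pending afterwards, start a new run on a persistent snapshot of the current forests, and advance it by the same number of steps. Output the result of the last finished run plus the number $d$ of updates since its snapshot. The worst-case update time is $O(\tau/\varepsilon)+\lambda^{O(1)}$.

Let $k$ be the current distance. If no run is pending, then $d=0$. Otherwise, let $k_0$ and $k_1$ be the distances in the snapshots of the last finished run and the pending run. The former finished at most $\varepsilon(k_0+1)/10$ updates after it started. The latter started at most one update after that, and it has been advanced during at most $\varepsilon(k_1+1)/10$ updates.

Each update changes the distance by at most one, so
$$d\le\varepsilon(k_0+k_1+2)/10\le\varepsilon(k+d+1)/5.$$
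Hence $d\le\varepsilon(k+1)/4$. As $d$ is an integer, $d\le\varepsilon k/2$ also holds when $k=0$. The output is at least $k_0+d\ge k$ and at most $(1+O(\varepsilon))(k+d)+d=(1+O(\varepsilon))k$. For large $N$, this is at most $(1+1/\log\log N)k$.

It remains to consider an adaptive adversary. Take first an ideal execution in which all equality tests are answered correctly. Each run uses fresh randomness on a snapshot that is fixed before the run starts, so all runs succeed with high probability. The ideal execution makes $\mathrm{poly}(N)$ equality tests and is independent of the fingerprints. With high probability, the fingerprints answer all these tests correctly, and then the real execution coincides with the ideal one. ∎
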